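# On the exponent in the polynomial bound for nodal sets

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We consider the zero sets of solutions of $\operatorname{div}(A\nabla u)=0$ in $\mathbb R^n$, with $A$ Lipschitz, and of Laplace eigenfunctions on smooth closed $n$-manifolds. By a theorem of Logunov, their measure is bounded by a power of the doubling index or of the eigenvalue. We prove that the exponent may be taken to be $O(n^{14/15})$, so that it grows sublinearly with the dimension.

## CONTENTS

1. Introduction
2. The main result
3. Growth profiles
4. Points of nearly constant frequency
5. Proof of the nodal estimate
6. The case of eigenfunctions

## 1. Introduction

We study the size of the zero set of a solution of the elliptic equation
$$\operatorname{div}(A(x)\nabla u)=0,\qquad x\in B_2\subset\mathbb R^n,$$
where $A$ is Lipschitz. We are interested in bounds
$$\mathcal H^{n-1}(\{u=0\}\cap B_{1/2})\le C(1+N)^{\beta},\tag{1.1}$$
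where $N$ is the doubling index of $u$, and in their counterparts
$$\mathcal H^{n-1}(\{\varphi=0\})\le C\lambda^{\alpha}\tag{1.2}$$
for eigenfunctions $-\Delta_g\varphi=\lambda\varphi$ on a smooth closed manifold. The question is how fast $\alpha$ and $\beta$ have to grow with $n$.

Yau [Y] conjectured that the nodal measure of an eigenfunction is comparable to $\lambda^{1/2}$, and Donnelly and Fefferman [DF] proved this for analytic metrics. For smooth metrics, Hardt and Simon [HS] obtained the upper bound $\lambda^{C\sqrt\lambda}$. Logunov proved (1.1) and (1.2) for smooth metrics, with unspecified exponents depending only on $n$ [Lo1], as well as the conjectured lower bound [Lo2]; cf. also [LM]. According to three recent preprints, the conjectured upper bound holds on surfaces [O1], fails in dimensions three and four [O2], and fails by a power of $\lambda$ in dimension five [O3]. In higher dimensions the problem is therefore to find the size of the exponent. Sharp exponents are also the subject of the preprint [S]. Only an excerpt of it was available to us, so we cannot compare its statements with ours, and we use nothing from it.

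We prove (cf. Theorems 2.1 and 2.2) that (1.1) and (1.2) hold with exponents $O(n^{14/15})$. By Weyl's law, the nodal measure of the $j$-th eigenfunction is then $O(j^{\epsilon_n})$, where $\epsilon_n\to0$ as $n\to\infty$. We are not aware of an earlier bound with an exponent $o(n)$.

As in [Lo1], the task is to show that few small balls retain a large doubling index. We pass to a limit $\phi$ of the functions $N^{-1}\log|u|$ and consider
$$F(x,\tau)=\max_y\Big(\phi(y)-\frac{|y-x|^2}{2\tau}\Big),\qquad Q(x,\tau)=\frac{|y(x,\tau)-x|^2}{\tau},$$
where $y(x,\tau)$ is a maximizer. These are the limiting forms of the logarithm of a Gaussian weighted norm and of its frequency function [P]. Averaging over the center of the Gaussian, and letting the center move with the scale, are techniques used for the parabolic frequency in [CK, KL].

Suppose that the frequency at $x$ is nearly constant over many scales. Moving $x$ a fraction $\theta$ of the way to $y$ destroys this property. The motion may, however, contract volume by the factor $(1-\theta)^n$, so it is useful only for $\theta\lesssim1/n$. This restriction leads to exponents which are at least linear in $n$.

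Three ingredients remove it. A three-ball inequality with moving centers shows that the field $y-x$ is almost monotone on the set of such points (Lemma 4.3). Kirszbraun's theorem, combined with Minty's correspondence between monotone and nonexpansive maps [M], then replaces $y-x$ by a nearby field which contracts volume much less (Lemma 4.4). The Jacobian bound in this step is of the type used for generalized geodesics in [AGS, Chapter 9]. These two steps bound the codimension of the exceptional set from below by $1-O(n^{-7/100})$. The last ingredient is an interpolation with a bound of codimension $3/2$, which we obtain by sliding paraboloids as in [Sa] (Lemma 4.2).

Section 2 contains the statements and the known results which we need. The limit functions are introduced in Section 3, and the two volume estimates are proven in Section 4. In Section 5 we deduce Theorem 2.1, and in Section 6 we treat eigenfunctions.

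## 2. The main result

Let $n\ge2$. We write $B_r(x)$ for the open ball, $B_r=B_r(0)$, and $|E|$ for the Lebesgue measure. We consider real, bounded, nontrivial weak solutions of
$$\operatorname{div}(A\nabla u)=0,\tag{2.1}$$
where $A$ is real and symmetric and
$$\Lambda^{-1}I\le A\le\Lambda I,\qquad |A(x)-A(y)|\le\Lambda|x-y|.\tag{2.2}$$
The doubling index is
$$N_u(x,r)=\log\frac{\sup_{B_{2r}(x)}|u|}{\sup_{B_r(x)}|u|}.$$

THEOREM 2.1. *There is an absolute constant $C_0$ such that, for every $n\ge2$, every solution of* (2.1)–(2.2) *in $B_2\subset\mathbb R^n$ satisfies*
$$\mathcal H^{n-1}(\{u=0\}\cap B_{1/2})\le C(n,\Lambda)\big(1+N_u(0,1)\big)^{C_0n^{14/15}}.\tag{2.3}$$

The corresponding statement for eigenfunctions is as follows.

THEOREM 2.2. *Let $(M,g)$ be a smooth closed connected Riemannian manifold of dimension $n\ge2$. If $\varphi\not\equiv0$ is real and $-\Delta_g\varphi=\lambda\varphi$ with $\lambda\ge1$, then*
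$$\mathcal H^{n-1}(\{\varphi=0\})\le C(M,g)\,\lambda^{C_0n^{14/15}}.$$
*In particular, the nodal measure of the $j$-th eigenfunction is $O(j^{2C_0n^{-1/15}})$.*

REMARK 2.3. The proof gives the exponent $Cn^{93/100}\log^2n$. We do not determine the optimal rate of growth. We also do not compute $C_0$, so the gain concerns large dimensions.

We use the following known results.

**(a)** The doubling inequality ([GL]; cf. also [LM]). If $u$ solves (2.1)–(2.2) in $B_{2R}(x_0)$, with $R\le1$, then
$$N_u(x,r)\le C_*\big(1+N_u(x_0,R)\big),\qquad x\in\bar B_R(x_0),\quad 0<r\le R/4,\tag{2.4}$$
where $C_*=C_*(n,\Lambda)\ge1$.

**(b)** The left side of (2.3) is bounded in terms of $n$, $\Lambda$, and an upper bound for $N_u(0,1)$ ([HS]; cf. also [NV]).

**(c)** Alexandrov's theorem [Vi, Theorem 14.25]. At almost every point, a convex function has a second order Taylor expansion, and every selection of its subdifferential is differentiable, with derivative equal to the Hessian.

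**(d)** The area formula [F, 3.1.8 and 3.2.5]. If a map $\Phi$ from an open subset of $\mathbb R^n$ to $\mathbb R^n$ is injective, and differentiable almost everywhere on a measurable set $U$, then $\Phi(U)$ contains a measurable set of measure $\int_U|\det\nabla\Phi|$.

**(e)** Kirszbraun's theorem [K, Va]. A $1$-Lipschitz map from a subset of a Hilbert space to $\mathbb R^n$ has a $1$-Lipschitz extension to the whole space.

Since the dependence on the dimension is the issue, the constants $C$, $c$, and those implicit in $O(\cdot)$ are absolute unless we say otherwise.

## 3. Growth profiles

Let $\Omega\subset\mathbb R^n$ be a ball, and let $\phi\colon\Omega\to[-\infty,\infty)$ be upper semicontinuous and not identically $-\infty$ on any ball. We call $\phi$ a *profile* if it has the following property.

**(P)** Suppose that $\psi$ is smooth, $\nabla\psi(y)\neq0$, and $\phi-\psi$ has a finite local maximum at $y$. Then, with $\omega=\nabla\psi(y)/|\nabla\psi(y)|$, there is a unit vector $e\perp\omega$ such that
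$$\partial_\omega^2\psi(y)+\partial_e^2\psi(y)\ge0.$$

This says that $-\psi$ violates Hörmander's condition for a Carleman weight [H, Chapter VIII]. To our understanding, a strict form of such an inequality also underlies the examples in [O2, O3]. The class of profiles is invariant under translations, dilations, and multiplication by positive constants.

LEMMA 3.1. *Let $u_j$ solve $\operatorname{div}(A_j\nabla u_j)=0$ in $B_4$, where the $A_j$ are symmetric and $A_j\to I$ in $W^{1,\infty}(B_4)$. Let $N_j\to\infty$ and $|u_j|\le e^{2N_j}$. Then*
$$\phi(y)=\limsup_{j\to\infty,\ y'\to y}\frac{\log|u_j(y')|}{N_j}\tag{3.1}$$
*is upper semicontinuous and satisfies* (P).

PROOF OF LEMMA 3.1. Semicontinuity follows from the definition. Suppose that (P) fails for some $\psi$ and $y$. In this proof the constants may depend on $n$ and $\psi$. After adding a constant and $|\cdot-y|^4$ to $\psi$, we may assume that $\phi-\psi$ vanishes at $y$ and is negative elsewhere in $\bar B_\rho(y)$, for all small $\rho$. Let $p=\nabla\psi(y)$ and $H=\nabla^2\psi(y)$, and choose $\mu$ with
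$$\max_{e\perp\omega,\ |e|=1}He\cdot e<\mu<-H\omega\cdot\omega.$$
Then $Hp\cdot p+\mu|p|^2<0$, and $\mu I-H+Mp\otimes p$ is positive definite for some $M>0$.

Set $b=A_j\nabla\psi$ and $\kappa=\operatorname{tr}H-2\mu$. For $w\in H^2$ supported in $B_\rho(y)$ and $t\geq1$, we have
$$e^{-t\psi}\operatorname{div}\big(A_j\nabla(e^{t\psi}w)\big)=Sw+tTw+t(\operatorname{div}b-\kappa)w,\tag{3.2}$$
where $Sw=\operatorname{div}(A_j\nabla w)+t^2(b\cdot\nabla\psi)w$ and $Tw=2b\cdot\nabla w+\kappa w$. Integrating by parts and freezing the coefficients, we obtain
$$(Sw,Tw)=2\int\big(\mu|\nabla w|^2-H\nabla w\cdot\nabla w\big)-2t^2\big(Hp\cdot p+\mu|p|^2\big)\int w^2+\mathcal R.$$
Only first derivatives of $A_j$ occur in the computation, so $|\mathcal R|\le o(1)\int(|\nabla w|^2+t^2w^2)$ as $\rho\to0$ and $j\to\infty$. Also $\|Tw\|^2\ge2\|b\cdot\nabla w\|^2-\kappa^2\|w\|^2$. Hence, for a fixed small $\rho$ and all large $j$ and $t$,
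$$\|Sw+tTw\|^2\ge2t\big((Sw,Tw)+M\|Tw\|^2\big)\ge ct^3\|w\|^2.$$
Absorbing the last term of (3.2), we get
$$t^3\int e^{-2t\psi}v^2\le C\int e^{-2t\psi}\big(\operatorname{div}(A_j\nabla v)\big)^2\tag{3.3}$$
for $v\in H^2$ supported in $B_\rho(y)$.

Take $t=N_j$ and $v=\chi u_j$, where $\chi\in C_c^\infty(B_{3\rho/4}(y))$ equals $1$ on $B_{\rho/2}(y)$. By (3.1) and compactness, there is $\delta>0$ such that $|u_j|\le e^{N_j(\psi-\delta)}$ on $\bar B_\rho(y)\setminus B_{\rho/4}(y)$ for large $j$. The gradient estimate on balls of radius $1/N_j$ shows that the right side of (3.3) is at most $e^{-\delta N_j}$ for large $j$.

On the other hand, along a subsequence there are points $y_j\to y$ with $e^{-N_j\psi(y_j)}|u_j(y_j)|=e^{o(N_j)}$. By the local boundedness estimate on $B_{1/N_j}(y_j)$, the left side of (3.3) is at least $e^{-o(N_j)}$. This is a contradiction. $\square$

For a profile $\phi$, and closed balls contained in $\Omega$, let
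$$m(x,r)=\max_{\bar B_r(x)}\phi,\qquad D(x,r)=\frac{m(x,2r)-m(x,r)}{\log2}.$$
In the next lemma we compare $\phi$ with limiting Carleman weights (cf. [DKSU]).

LEMMA 3.2. *The function $m(x,r)$ is convex in $\log r$, and thus $D(x,r)$ is nondecreasing in $r$. If $\bar B_{5r}(x)\subset\Omega$ and $|z|\le cr$, then*
$$m(x+z,2r)-m(x,r)\le\Big(\frac12+\frac{C|z|^2}{r^2}\Big)\big(m(x+5z,4r)-m(x,r)\big).\tag{3.4}$$

PROOF OF LEMMA 3.2. Let $G$ be open with $\bar G\subset\Omega$. Suppose that $\psi$ is smooth near $\bar G$, has no critical points, and satisfies $\partial_\omega^2\psi+\partial_e^2\psi=0$ for all unit $e\perp\omega=\nabla\psi/|\nabla\psi|$. Then
$$\max_{\bar G}(\phi-\beta\psi)=\max_{\partial G}(\phi-\beta\psi),\qquad\beta\ge0.\tag{3.5}$$
Indeed, let $\beta>0$ and let $\eta>0$ be small. For $\beta\psi-\eta\psi^2$, the sum of the two second derivatives equals $-2\eta|\nabla\psi|^2<0$. By (P), the function $\phi-\beta\psi+\eta\psi^2$ has no maximum in $G$. We let $\eta\to0$, and then $\beta\to0$ for the remaining case.

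The hypothesis holds for $\psi=y_1$, so $m(x,r)$ is attained on $\partial B_r(x)$. It holds for $\psi=\log|y-x|$, which gives the convexity. It also holds for $\psi=\log|y-P|-\log|y-P'|$ with $P\neq P'$. Indeed, if $g$ and $h$ are the difference and the sum of the gradients of the two logarithms, then
$$\nabla\psi=g,\qquad\nabla^2\psi=(g\cdot h)I-g\otimes h-h\otimes g.$$

To prove (3.4), let $x=0$, $r=1$, and $P=-z/3$. The function
$$\psi(y)=\log|y-P|-\tfrac12\log\big(1-2P\cdot y+|P|^2|y|^2\big)$$
is, up to a constant, of one of these types, with $P'=P/|P|^2$ if $P\ne0$. It vanishes on $\partial B_1$, and
$$\psi(y)=\log|y|-\tfrac13\big(1-|y|^{-2}\big)z\cdot y+O(|z|^2),\qquad1\le|y|\le5.$$
On $\partial B_2(z)$ we have $\log|y|=\log2+\frac14z\cdot y+O(|z|^2)$, so $\psi=\log2+O(|z|^2)$ there. On $\partial B_4(5z)$ we have $\log|y|=\log4+\frac5{16}z\cdot y+O(|z|^2)$, so $\psi=\log4+O(|z|^2)$ there. We apply (3.5) with
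$$G=B_4(5z)\setminus\bar B_1,\qquad\beta=\frac{m(5z,4)-m(0,1)}{\log4-C|z|^2}.$$
It gives $\phi\le m(0,1)+\beta\psi$ in $G$. Evaluating this on $\partial B_2(z)$ yields (3.4). $\square$

## 4. Points of nearly constant frequency

In this section $\phi$ is a profile, and
$$0<a\le a_0,\qquad\sqrt a\le\epsilon\le1,\qquad L=\frac1a,\qquad\alpha=\frac{\epsilon a}{\log L},\tag{4.1}$$
where $a_0$ is a small absolute constant. We call a point $x$ *flat* if $\bar B_{2L}(x)\subset\Omega$ and
$$1\le D(x,1/64)\le D(x,L)\le1+\alpha.$$
By convexity, a flat point satisfies
$$\log\frac sr\le m(x,s)-m(x,r)\le(1+\alpha)\log\frac sr,\qquad\frac1{32}\le r\le s\le L.\tag{4.2}$$

Let $E$ be any nonempty set of flat points, and denote $E_t=\{x:\operatorname{dist}(x,E)<t\}$. If $x_0\in E$ and $|x-x_0|<a$, then $m(x_0,r-a)\le m(x,r)\le m(x_0,r+a)$. Hence $m(x,1)=m(x_0,1)+O(a)$, and
$$m(x,r)=m(x,1)+\log r+O(a),\qquad x\in E_a,\quad\frac1{16}\le r\le\frac L2.\tag{4.3}$$

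For $x\in E_1$ and $\tau\in[1/4,4]$, define
$$F(x,\tau)=\max_{|y-x|\le16}\Big(\phi(y)-\frac{|y-x|^2}{2\tau}\Big).$$
Choose a maximizer $y=y(x,\tau)$, and set $\nu=y-x$ and $c_\tau=\frac12(\log\tau-1)$. We first show that moving in a direction close to $\nu$ leads away from $E$.

LEMMA 4.1. *For $x\in E_a$ and $\tau\in[1/4,4]$, we have*
$$F(x,\tau)=m(x,1)+c_\tau+O(a),\qquad|\nu|=\sqrt\tau+O(\sqrt a).\tag{4.4}$$
*Moreover, if $|z|\le3\sqrt a$, then*
$$\operatorname{dist}(x+z,E)\ge\frac{\nu\cdot z-|z|^2/2}{\sqrt\tau}-C\epsilon a.\tag{4.5}$$

PROOF OF LEMMA 4.1. Let $x_1\in E$. For $0<s\le17$, we have
$$m(x_1,s)\le m(x_1,1)+\log\sqrt\tau+\frac s{\sqrt\tau}-1+C\alpha.$$
For $s\ge1/16$ this follows from (4.2) and the concavity of the logarithm. For smaller $s$ it follows from $m(x_1,s)\le m(x_1,1)-\log16$. Consequently, if $|x'-x_1|\le1$ and $|y'-x'|\le16$, then
$$\phi(y')-\frac{|y'-x'|^2}{2\tau}\le m(x_1,1)+c_\tau+\frac{|x'-x_1|}{\sqrt\tau}-\frac12\Big(\frac{|y'-x'|}{\sqrt\tau}-1\Big)^2+C\alpha.\tag{4.6}$$
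On the other hand,
$$F(x,\tau)\ge m(x,\sqrt\tau)-\tfrac12.\tag{4.7}$$
We use (4.6) with $x'=x$ and $|x-x_1|<a$. Together with (4.7) and (4.3), this gives (4.4).

For (4.5), take any $x_1\in E$ with $d=|x+z-x_1|\le a+|z|$. Applying (4.6) with $x'=x+z$ and $y'=y(x,\tau)$, we get
$$F(x,\tau)+\frac{\nu\cdot z-|z|^2/2}{\tau}\le m(x_1,1)+c_\tau+\frac d{\sqrt\tau}+C\alpha.\tag{4.8}$$
Let $\ell=L/4$. Since $|x_1-x|\le7\sqrt a$, the lower bound in (4.2) gives
$$m(x_1,1)\le m(x,\ell)-\log(\ell-7\sqrt a)\le m(x,\ell)-\log\ell+Ca^{3/2}.$$
The upper bound in (4.2), at a flat point within distance $a$ of $x$, gives $D(x,\ell)\le1+\alpha+Ca^2$. By convexity,
$$m(x,\ell)-\log\ell\le m(x,\sqrt\tau)-\log\sqrt\tau+(\alpha+Ca^2)\log L.$$
The last two inequalities, (4.7), and (4.1) imply $m(x_1,1)+c_\tau\le F(x,\tau)+C\epsilon a$. We insert this in (4.8) and take the infimum over $x_1$. $\square$

By (4.4), we have $|\nu|\le3$ on $E_a$. Thus, near any point of $E_a$, the function $F$ is a maximum over a fixed compact set. In particular, $\tau F+|x|^2/2$ is locally convex in $x$, with subgradient $y$. We also have
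$$\big(y(x,\tau)-y(x',\tau)\big)\cdot(x-x')\ge0,\qquad x,x'\in E_a.\tag{4.9}$$
If $|x-x'|\le12$, this holds because each maximizer competes in the other problem. Otherwise it follows from $|\nu|\le3$.

The first volume estimate has codimension two, but it only reaches distances of order $1/n$.

LEMMA 4.2. *There is an absolute constant $C_1\geq1$ such that, for every integer $q\ge1$ with $C_1qa\le\min\{1/n,\sqrt a\}$,*
$$|E_a|\le Cq^{-2}|E_{3C_1qa}|.$$

PROOF OF LEMMA 4.2. Let $x\in E_a$. By (4.4),
$$F(x,\tau)=\max_{0<s\le2}\big(m(x,s\sqrt\tau)-s^2/2\big),$$
so $F$ is convex in $\log\tau$. Set $Q=|\nu|^2/\tau$. Keeping the maximizer fixed and varying $\tau$, we see that $Q/2$ is a subgradient of $F$ with respect to $\log\tau$. Hence $Q$ is nondecreasing in $\tau$, and (4.4) gives
$$Q(x,\tau)=1+O(a),\qquad1\le\tau\le2.\tag{4.10}$$

In the variables $(\xi,\mu)=(x/\tau,1/\tau)$, the function
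$$F+\frac{|x|^2}{2\tau}=\max_y\Big(\phi(y)+\xi\cdot y-\frac{\mu|y|^2}2\Big)$$
is locally convex, with subgradient $(y,-|y|^2/2)$. At a point where (c) applies, the symmetry of the Hessian gives $\partial_\mu y=-(\nabla_\xi y)y$. Therefore $W=\nabla_xy$ is symmetric and nonnegative, and $\tau\partial_\tau y=W\nu$. It follows that
$$\tau\partial_\tau Q=Q\,(2W\omega\cdot\omega-1),\qquad\omega=\frac\nu{|\nu|}.$$
By (4.10), we have $\int_1^2\partial_\tau Q\,d\tau\le Ca$, and the integrand is nonnegative. Fubini's theorem and Chebyshev's inequality provide $\tau\in(1,2)$ and a measurable set $U\subset E_a$, with $|U|\ge|E_a|/2$, on which (c) applies and
$$W\omega\cdot\omega\le\tfrac12+Ca.\tag{4.11}$$

We fix this $\tau$ and claim that $W$ has an eigenvalue at least $c/a$ at each $x\in U$. Let $M=W+aI$ and $f=\tau F+|\cdot|^2/2$. For small $h$, and for $y'$ near $y=y(x,\tau)$,
$$\tau\phi(y')\le f(x+h)-(x+h)\cdot y'+\frac{|y'|^2}2,\qquad f(x+h)\le f(x)+y\cdot h+\frac{Mh\cdot h}2.$$
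The choice $h=M^{-1}(y'-y)$ gives
$$\tau\phi(y')\le f(x)-x\cdot y'+\frac{|y'|^2}2-\frac12M^{-1}(y'-y)\cdot(y'-y),$$
with equality at $y'=y$. At that point the right side has gradient $\nu$ and Hessian $I-M^{-1}$. By (P), there is a unit vector $e$ such that
$$M^{-1}\omega\cdot\omega+M^{-1}e\cdot e\le2.$$
By (4.11), we have $M^{-1}\omega\cdot\omega\ge(M\omega\cdot\omega)^{-1}\ge2-Ca$. Thus $M^{-1}e\cdot e\le Ca$, which proves the claim.

For $0<\theta\le\min\{1/n,\sqrt a\}$, let $\Phi_\theta(x)=x+\theta\nu(x,\tau)$. This map is injective by (4.9). On $U$,
$$\det\nabla\Phi_\theta=\det\big((1-\theta)I+\theta W\big)\ge(1-\theta)^{n-1}\frac{c\theta}a\ge\frac{c\theta}{3a}.$$
By Lemma 4.1 and the triangle inequality,
$$\operatorname{dist}(\Phi_\theta(x),E)=\theta\sqrt\tau+O(a).$$
If $C_1$ is large, the sets $\Phi_\theta(U)$ with $\theta=C_1ia$, $i=1,\dots,q$, are therefore disjoint subsets of $E_{3C_1qa}$. By (d), we obtain $|E_{3C_1qa}|\ge cq^2|U|$. $\square$

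For the rest of the section we set $\tau=1$ and omit it from the notation. The inequality (4.9) then reads $(\nu(x')-\nu(x))\cdot(x'-x)\ge-|x'-x|^2$. Flatness at the larger scales improves the coefficient on the right side, at the price of an additive error.

LEMMA 4.3. *If $J\ge0$ is an integer with $2^J\le L/8$, then*
$$\big(\nu(x')-\nu(x)\big)\cdot(x'-x)\ge-C5^Ja-C\Big(\frac58\Big)^J|x'-x|^2,\qquad x,x'\in E_a.\tag{4.12}$$

PROOF OF LEMMA 4.3. Fix $x\in E_a$, write $y=y(x)$ and $\nu=\nu(x)$, and let
$$g_j(z)=m(x+z,2^j)-m(x,2^j).$$
We first show that
$$g_0(z)\ge\nu\cdot z-C(a+|z|^2),\qquad|z|\le c.\tag{4.13}$$
By (4.3) and inclusion of balls, $m(x+z,r)=m(x,1)+\log r+O(a+|z|)$ for $1/4\le r\le4$. By convexity, the slopes of $m(x+z,r)$ with respect to $\log r$ are $1+O(a+|z|)$ for $1/2\le r\le2$. Now $\rho=|\nu-z|$ equals $1+O(\sqrt a+|z|)$, and $m(x+z,\rho)\ge\phi(y)$. Hence
$$m(x+z,1)\ge\phi(y)-\log\rho-C(a+|z|^2).$$
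By (4.7), we have $\phi(y)\ge m(x,1)+(|\nu|^2-1)/2$. Since $\log\rho\le(\rho^2-1)/2$, the bound (4.13) follows.

Next, apply (3.4) with $r=2^{j-1}$, where $0\le j<J$. By (4.3), the last factor in (3.4) is at most $m(x,5r)-m(x,r)\le C$. Using (4.3) once more, we get
$$g_{j+1}(5z)\ge2g_j(z)-Ca-C4^{-j}|z|^2,\qquad|z|\le c2^j.\tag{4.14}$$
Let $|z|\le c2^J$ and $z_j=5^{j-J}z$, so that $|z_j|\le c2^j$. We use (4.14) at $z_j$, divide by $2^{j+1}$, and sum over $j$. With (4.13), this gives
$$2^{-J}g_J(z)\ge5^{-J}\nu\cdot z-Ca-C25^{-J}|z|^2\sum_{j=0}^{J}\Big(\frac{25}8\Big)^j.$$
Multiplying by $5^J$, we arrive at
$$\Big(\frac52\Big)^J\big(m(x+z,2^J)-m(x,2^J)\big)\ge\nu(x)\cdot z-C5^Ja-C\Big(\frac58\Big)^J|z|^2.\tag{4.15}$$

If $|x'-x|\le c2^J$, we take $z=x'-x$ in (4.15) and add the same inequality with $x$ and $x'$ interchanged. The left sides cancel, and (4.12) follows. If $|x'-x|>c2^J$, then the left side of (4.12) is at least $-6|x'-x|\ge-C2^{-J}|x'-x|^2$, which suffices. $\square$

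The second volume estimate has codimension close to one, and it allows $a$ to be much larger than $1/n$.

LEMMA 4.4. *Suppose that $\epsilon$ is less than a small absolute constant, and that an integer $J\ge0$ satisfies*
$$5^Ja\le5\epsilon^2,\qquad na\Big(\frac58\Big)^J\le\epsilon.\tag{4.16}$$
*Then*
$$|E_a|\le\Big(\frac12+C\epsilon\Big)|E_{(2+C\epsilon)a}|.$$

PROOF OF LEMMA 4.4. We have $2^J\le\sqrt{5/a}\le L/8$, so Lemma 4.3 applies. Write the right side of (4.12) as $-\eta^2-\sigma|x'-x|^2$, with $\eta,\sigma>0$. By (4.16),
$$\eta\le C\epsilon,\qquad na\sigma\le C\epsilon.$$
For $x\in E_a$, set
$$v(x)=\nu(x)+\sigma x,\qquad w(x)=v(x)+x=y(x)+\sigma x.$$
Then $(v(x')-v(x))\cdot(x'-x)\ge-\eta^2$, which is equivalent to
$$\big|(v(x')-x')-(v(x)-x)\big|^2\le|w(x')-w(x)|^2+4\eta^2.$$
Let $(e_x)$ be the standard orthonormal basis of $\ell^2(E_a)$. The last inequality says that the map
$$\big(w(x),\sqrt2\,\eta\,e_x\big)\longmapsto v(x)-x$$
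is $1$-Lipschitz on a subset of $\mathbb R^n\oplus\ell^2(E_a)$. We extend it by (e), restrict the extension to $\mathbb R^n\oplus\{0\}$, and mollify. The result is a smooth $1$-Lipschitz map $T\colon\mathbb R^n\to\mathbb R^n$ with
$$|T(w(x))-(v(x)-x)|\le2\eta,\qquad x\in E_a.$$
The map $V(w)=(w+T(w))/2$ is monotone, and the field $X(x)=V(w(x))-\sigma x$ satisfies
$$|X-\nu|\le\eta\quad\text{on }E_a.\tag{4.17}$$

For $0<t\le2a$, consider
$$\Psi(x)=x+tX(x)=(1-t\sigma)x+tV(w(x)).$$
By the monotonicity of $V$ and (4.9),
$$\big(\Psi(x')-\Psi(x)\big)\cdot\big(w(x')-w(x)\big)\ge(1-t\sigma)\sigma|x'-x|^2,$$
so $\Psi$ is injective. By (c), the matrix $W=\nabla w$ exists and is symmetric and positive definite almost everywhere. At such points,
$$W^{1/2}(\nabla\Psi)W^{-1/2}=(1-t\sigma)I+tW^{1/2}(\nabla V)W^{1/2}.$$
The symmetric part of this matrix is at least $(1-t\sigma)I$, so all its singular values are at least $1-t\sigma$. Therefore
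$$|\det\nabla\Psi|\ge(1-t\sigma)^n\ge1-C\epsilon.\tag{4.18}$$

By (4.4), (4.17), and $\sqrt a\le\epsilon$, both $|X|$ and $\nu\cdot X$ are $1+O(\epsilon)$. Thus (4.5) and the triangle inequality give
$$t-C\epsilon a\le\operatorname{dist}(\Psi(x),E)<a+t+C\epsilon a.$$
Take $t=(1+C\epsilon)a$, with the constant from the lower bound. Then $\Psi(E_a)$ is disjoint from $E_a$, and both sets lie in $E_{(2+C\epsilon)a}$, after increasing $C$. By (d) and (4.18), we conclude that $|E_{(2+C\epsilon)a}|\ge(2-C\epsilon)|E_a|$. $\square$

## 5. Proof of the nodal estimate

We now convert the volume estimates into moment bounds. We call a pair $(k,\gamma)$, with $k\geq1$, *admissible* if there is a constant $C(n,k,\gamma)$ such that
$$\sum_iD(x_i,r)^k\le C(n,k,\gamma)\,r^{\gamma-n}\tag{5.1}$$
whenever

- $\phi$ is a profile on $B_4$ with $D\le2$ on $\bar B_1\times(0,1]$,
- $0<r\le1$, and the points $x_i\in\bar B_1$ are $r/16$-separated.

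By Hölder's inequality, the admissible pairs form a convex set.

LEMMA 5.1. *Let $a$, $\epsilon$, and $L$ be as in* (4.1). *Suppose that $2\le K\le L$ and that $|E_a|\le\kappa|E_{Ka}|$ for every profile and every set $E$ of its flat points. If $0<\gamma\le2$ and $\kappa K^\gamma\le1-a$, then $(k,\gamma)$ is admissible for*
$$k=\frac{C\log^2L}{\epsilon a},$$
*where $C$ is a sufficiently large absolute constant.*

PROOF OF LEMMA 5.1. For $s>0$ and $0<r\le64$, let
$$S(s,r)=\{x\in\bar B_1:D(x,r/64)\ge s\},\qquad V(s,r)=|S(s,r)+B_{ar}|.$$
Suppose that $r\le a$, and let
$$E=\{x\in S(s,r):D(x,Lr)\le(1+\alpha)s\}.$$
The points of $r^{-1}E$ are flat for the profile $s^{-1}\phi(r\,\cdot)$. Also, $E\subset S(s,Kr)$ by the monotonicity of $D$, while $S(s,r)\setminus E\subset S((1+\alpha)s,64Lr)$. Hence
$$V(s,r)\le\kappa V(s,Kr)+V\big((1+\alpha)s,64Lr\big).$$
The function $I(r)=\int_0^\infty ks^{k-1}V(s,r)\,ds$ is bounded by $2^k|B_2|$, and it satisfies
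$$I(r)\le\kappa I(Kr)+(1+\alpha)^{-k}I(64Lr),\qquad r\le a.$$
Since $k\alpha=C\log L$, we have $(1+\alpha)^{-k}(64L)^2\le a$, and thus
$$\kappa K^\gamma+(1+\alpha)^{-k}(64L)^\gamma\le1.$$
The bound $I(r)\le2^k|B_2|(r/a)^\gamma$ holds for $r\ge a$. It extends to all smaller $r$ by induction over dyadic intervals, because $Kr$ and $64Lr$ are at least $2r$.

Finally, let $x_i$ be as in (5.1). The balls $B_{ar}(x_i)$ are disjoint, so $|B_{ar}|\sum_iD(x_i,r)^k\le I(64r)$. This gives (5.1). $\square$

LEMMA 5.2. *For every $n\ge2$, there is an admissible pair with $\gamma>1$ and $k\le Cn^{93/100}\log^2n$.*

PROOF OF LEMMA 5.2. First take $\epsilon=1$. In Lemma 4.2, fix an absolute integer $q$ so large that $\kappa=Cq^{-2}$ and $K=3C_1q$ satisfy $\kappa K^{3/2}\le1/2$. Then let $a=c/n$, with $c$ so small that Lemmas 4.2 and 5.1 apply. We obtain an admissible pair
$$(k_2,3/2),\qquad k_2\le Cn\log^2n.$$
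This proves the assertion when $n$ is less than any fixed absolute constant.

For large $n$, take
$$\epsilon=n^{-7/100},\qquad a=n^{-86/100},$$
and let $J$ be the least integer with $(8/5)^J\ge n^{21/100}$. Then $na(5/8)^J\le\epsilon$. Since $5^{31}<2^{72}$, we have $5<(8/5)^{24/7}$. Hence $5^{J-1}\le n^{72/100}$, and so $5^Ja\le5\epsilon^2$. Thus (4.16) holds.

Lemma 4.4 provides $\kappa=1/2+C\epsilon$ and $K=2+C\epsilon$. For a large absolute constant $C_2$, we have $\kappa K^{1-C_2\epsilon}\le1-\epsilon\le1-a$. By Lemma 5.1, we obtain an admissible pair
$$(k_1,1-C_2\epsilon),\qquad k_1\le Cn^{93/100}\log^2n.$$

The convex combination of the two pairs, with the weight $4C_2\epsilon$ on $(k_2,3/2)$, satisfies
$$\gamma\ge1+C_2\epsilon,\qquad k\le k_1+4C_2\epsilon k_2\le Cn^{93/100}\log^2n.\qquad\square$$

It remains to return to solutions. The induction on scales below follows [Lo1, Section 6].

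PROOF OF THEOREM 2.1. Fix $(k,\gamma)$ from Lemma 5.2, and note that $k\le C_0n^{14/15}$ for an absolute $C_0$. From now on, the constants may depend on $n$.

For $0<\delta\le1/2$ and $N\ge1$, let $\mathcal S(\delta,N)$ be the class of solutions of (2.1) in $B_4$ such that $|A-I|\le\delta$, $\operatorname{Lip}A\le\delta$, and
$$N_u(x,r)\le N\quad\text{whenever }B_{2r}(x)\subset B_4.$$
Let $C_*=C_*(n,2)$. Since $\gamma>1$, we may fix $\rho\le1/32$ so small that
$$C_*^k\,C(n,k,\gamma)\,\rho^{n-1}(16\rho)^{\gamma-n}\le\tfrac14.\tag{5.2}$$
Let $\{x_i\}$ be a maximal $\rho$-separated subset of $\bar B_1$, so that the balls $B_\rho(x_i)$ cover $B_1$. If $u\in\mathcal S(\delta,N)$, then (2.4) shows that
$$u(x_i+\rho\,\cdot)\in\mathcal S(\delta,N^{(i)}),\qquad N^{(i)}=\min\big\{N,\ C_*(1+N_u(x_i,16\rho))\big\}.\tag{5.3}$$

We claim that there are $\delta>0$ and $N_0\geq1$ such that
$$\rho^{n-1}\sum_i(N^{(i)})^k\le\tfrac12N^k,\qquad u\in\mathcal S(\delta,N),\quad N\ge N_0.\tag{5.4}$$
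Otherwise, (5.4) fails for a sequence $u_j\in\mathcal S(\delta_j,N_j)$ with $\delta_j\to0$ and $N_j\to\infty$. Normalize $\sup_{B_1}|u_j|=1$, so that $|u_j|\le e^{2N_j}$ in $B_4$, and set
$$m_j(x,r)=N_j^{-1}\log\sup_{B_r(x)}|u_j|.$$
For each fixed ball, these numbers are also bounded from below, by the doubling bound along a chain of balls. Pass to a subsequence along which they converge for all balls with rational center and radius, and define $\phi$ by (3.1).

If $r<r'$ and $\bar B_{r'}(x)\subset B_4$, then
$$\limsup_jm_j(x,r)\le m(x,r)\le\liminf_jm_j(x,r').$$
The first inequality follows by compactness, and the second by inserting a rational ball between the two. Hence $m$ is finite, and $\phi$ is a profile by Lemma 3.1. By Lemma 3.2, the function $m$ is continuous in $r$, so $m_j\to m$ pointwise. Consequently,
$$N_{u_j}(x,r)/N_j\to D(x,r)\log2,\qquad x\in\bar B_1,\quad0<r\le1.$$
In particular, $D\le2$ there. Now (5.1) with $r=16\rho$, together with (5.2), gives
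$$\limsup_j\rho^{n-1}\sum_i\big(N_j^{(i)}/N_j\big)^k\le\tfrac14.$$
This contradiction proves (5.4).

Let $h(N)$ be the supremum of $\mathcal H^{n-1}(\{u=0\}\cap B_1)$ over $\mathcal S(\delta,N)$. This function is nondecreasing, and it is finite by (b). Fix $N'\ge N_0$, and let $G=\sup_{1\le N\le N'}h(N)/N^k$. If $N_0\le N\le N'$ and $u\in\mathcal S(\delta,N)$, then (5.3) and (5.4) give
$$\mathcal H^{n-1}(\{u=0\}\cap B_1)\le\rho^{n-1}\sum_ih(N^{(i)})\le\tfrac12GN^k.$$
Thus $G\le\max\{h(N_0),G/2\}$. Since $N'$ is arbitrary,
$$h(N)\le h(N_0)N^k,\qquad N\ge1.\tag{5.5}$$

Finally, let $u$ be as in the theorem, and let $x_0\in\bar B_{1/2}$. The function
$$\tilde u(x)=u\big(x_0+sA(x_0)^{1/2}x\big)$$
solves an equation of the form (2.1) in $B_4$. If $s=s(n,\Lambda)$ is small, then its matrix satisfies $|\tilde A-I|\le\delta$ and $\operatorname{Lip}\tilde A\le\delta$. Under this change of variables, the image of a ball lies between two concentric balls whose radii have ratio $\Lambda$. A bounded number of applications of (2.4) therefore shows that
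$$\tilde u\in\mathcal S\big(\delta,\ C(n,\Lambda)(1+N_u(0,1))\big).$$
We apply (5.5) and cover $\bar B_{1/2}$ by $C(n,\Lambda)$ images of $B_1$. This proves (2.3). $\square$

## 6. The case of eigenfunctions

We use the standard harmonic extension. We also use the estimate of Donnelly and Fefferman [DF],
$$\sup_{B^g_{2r}(p)}|\varphi|\le e^{C\sqrt\lambda}\sup_{B^g_r(p)}|\varphi|,\qquad p\in M,\quad0<r\le r_0,\tag{6.1}$$
for geodesic balls, where $C$ and $r_0$ depend on $(M,g)$.

PROOF OF THEOREM 2.2. The function $u(x,t)=\varphi(x)e^{\sqrt\lambda\,t}$ is harmonic on $M\times\mathbb R$. In local coordinates it solves (2.1) in dimension $n+1$, with $A=\sqrt{\det g}\,\operatorname{diag}(g^{-1},1)$.

Choose finitely many small charts, each rescaled to contain $\bar B_2\subset\mathbb R^n$, such that the images of $B_{1/4}$ cover $M$. In each chart, (2.2) holds with $\Lambda=\Lambda(M,g)$, and (6.1) gives $N_u(0,1)\le C(M,g)\sqrt\lambda$. The zero set of $u$ is $\{\varphi=0\}\times\mathbb R$. Applying Theorem 2.1 in each chart and summing, we obtain
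$$\mathcal H^{n-1}(\{\varphi=0\})\le C(M,g)\lambda^{C_0(n+1)^{14/15}/2}\le C(M,g)\lambda^{C_0n^{14/15}}.$$
The last assertion of the theorem follows from Weyl's bound $\lambda_j\le C(M,g)j^{2/n}$. $\square$
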